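\documentclass[oneside,11pt]{article}

\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\DD}{\mathbb D}
\newcommand{\e}{\varepsilon}
\newcommand{\euc}{\mathfrak e}
\newcommand{\hn}{\mathfrak n}
\newcommand{\ba}{\mathbf a}
\newcommand{\bn}{\mathbf n}
\newcommand{\E}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bv}{\bar v}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Vol}{\mathrm{dVol}}
\DeclareMathOperator{\dist}{dist}
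\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Imm}{Imm}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Div}{div}

\numberwithin{equation}{section}

\begin{document}

\title{Smooth metrics without local isometric immersions\\ of finite bending energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a smooth Riemannian metric on the plane such that no neighborhood of the origin has an isometric immersion into $\R^3$ of class $W^{2,2}$. In particular, the local isometric immersion problem for smooth surfaces has a negative answer in the classes $C^2$ and $C^{1,1}$. The origin can be replaced by any closed nowhere dense set, and the property is generic among metrics that are Euclidean to infinite order on that set. In terms of non-Euclidean elasticity, there is a smooth reference metric for which every piece of the body around a given point, however small, has elastic energy much larger than the square of the thickness, whatever the reference second fundamental form. The main tool is a Pohozaev-type inequality for the Darboux equation near a small island of negative curvature, which holds for all $W^{2,2}$ height functions.
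\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

By the fundamental theorem of surface theory, a smooth metric $g$ on a disc is realized by a smooth surface in $\R^3$ precisely when the Gauss--Codazzi--Mainardi equations for $g$ have a smooth solution $b$. The \emph{local isometric immersion problem} asks whether every smooth metric can be realized near a given point, and with what regularity; see \cite{HH06} for its long history.

The same question decides which theory describes a thin pre-stressed body. In non-Euclidean elasticity \cite{ESK09}, a shell of thickness $h$ is a domain $\Omega\subset\R^2$ with a reference metric $g$ and a reference shape operator $S$. A configuration $f:\Omega\to\R^3$ has the energy
\begin{equation}\label{eq:energy}
\E_h(f)=\int_\Omega\Big(\dist^2\big(df,O(g,\euc)\big)+h^2\,|df\circ(S-S_f)|^2\Big)\,\Vol_g ,
\end{equation}
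where $\euc$ is the Euclidean metric, $O(g,\euc)$ is the set of linear isometries into $\R^3$, and $S_f$ is the shape operator of $f$. This energy is defined on the space $\Imm_2(\Omega;\R^3)$ of $W^{1,2}$ maps of full rank almost everywhere whose unit normal $\hn_f$ is in $W^{1,2}$. Alpern, Kupferman and Maor \cite{AKM22} proved that $\inf\E_h$ vanishes only if $g$ and $S$ are compatible. For incompatible data, one wants to know the size of $\inf\E_h$ as $h\to0$. It is $O(h^2)$, and the body is governed by a bending theory, exactly when $g$ has an immersion of the following kind \cite{LP11,KS14}.

\begin{definition}
A \textbf{finite-bending isometric immersion} of $(\Omega,g)$ is a map $f\in W^{2,2}(\Omega;\R^3)$ with $f^*\euc=g$ almost everywhere. Its \textbf{bending energy} is
\[
\cB(f)=\int_\Omega|b_f|_g^2\,\Vol_g,
\]
where $b_f$ is the second fundamental form of $f$.
\end{definition}

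Such maps are more flexible than smooth immersions. Where the curvature is negative they may have branch points, and they need not be limits of smooth isometric immersions \cite{DKM26}. One may therefore hope that every sufficiently small piece of a smooth surface has one. Our main result is that this is false.

\begin{theorem}\label{thm:local}
Let $\cZ\subset\R^2$ be closed and nowhere dense. Let $\cG_\cZ$ be the space of smooth metrics $g$ on $\R^2$ such that $g-\euc$ vanishes to infinite order on $\cZ$, with the $C^\infty_\loc$ topology. For every $g$ in a dense $G_\delta$ subset of $\cG_\cZ$, no open set that meets $\cZ$ has an isometric immersion into $\R^3$ of class $W^{2,2}_\loc$.

In particular, there is a smooth metric on $\R^2$ such that no neighborhood of the origin has an isometric immersion into $\R^3$ of class $C^2$, $C^{1,1}$ or $W^{2,2}$.
\end{theorem}

The set $\cZ$ may have positive measure. It cannot have interior points, because smooth local isometric immersions exist wherever the Gauss curvature is nonzero or vanishes identically, and these points are dense.

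Theorem~\ref{thm:local} follows from a statement about the unit disc $\DD$: the least bending energy is unbounded in every $C^\infty$ neighborhood of the flat metric.

\begin{theorem}\label{thm:disc}
Let $k\ge2$ be an integer and let $\e,\Lambda>0$. There is a smooth metric $g$ on $\overline\DD$, equal to $\euc$ near $\partial\DD$, such that $\|g-\euc\|_{C^k}<\e$ and $(\DD,g)$ has no finite-bending isometric immersion with $\cB(f)\le\Lambda$.
\end{theorem}

The consequence for elasticity holds both for \eqref{eq:energy} and for the three-dimensional plate energy
\[
E_h(F)=\frac1h\int_{\Omega\times(-h/2,h/2)}\dist^2\big(dF,\SO(G,\euc)\big)\,\Vol_G,\qquad G=g+dt^2 .
\]

\begin{corollary}\label{cor:energy}
Let $g$ satisfy the conclusion of Theorem~\ref{thm:local}. For every bounded Lipschitz domain $\Omega$ that meets $\cZ$ and every bounded reference shape operator $S$,
\[
\lim_{h\to0}\,h^{-2}\inf\E_h=\infty
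\qquad\text{and}\qquad
\lim_{h\to0}\,h^{-2}\inf E_h=\infty .
\]
In particular, $\Imm_2(\Omega;\R^3)$ contains no isometric immersion.
\end{corollary}

\paragraph{Sketch of proofs}
Each component $v$ of an isometric immersion solves the Darboux equation, whose principal part is $\det D^2v=K$. Suppose that $K=x^2+y^2-\rho^2$, so that the curvature is negative on a small island, and let $\bv$ be a smooth solution close to $x^2/2$ near the origin. The operator
\[
Y=8x\,\partial_x+y\,\partial_y-3
\]
generates a scaling that preserves the cubic functional $\int u\det D^2u$. Because of this, every compactly supported $u$ satisfies
\begin{equation}\label{eq:model}
\int\big(\det D^2(\bv+u)-\det D^2\bv\big)\,Yu=\frac12\int\cof D^2(Y\bv)\,(Du,Du).
\end{equation}
There is no cubic term, so $u$ need not be small or smooth. Moreover, after a projective change of variables $Y\bv$ is strictly convex, although $\bv$ is not. Now add to $K$ a tiny source of mean zero, concentrated at the origin. The vector field in $Y$ vanishes there, so \eqref{eq:model} shows that the response $u$ is as small as it would be for an elliptic equation. But the equation is hyperbolic at the origin, and the source must send a larger wave along the characteristics. Hence there is no solution.

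To use this, we must show that \emph{every} immersion of bounded bending energy agrees with a suitable smooth $\bv$ on a curve around some island. We arrange this by three successive small perturbations of the flat metric. The first forces the immersion to bend along one of three segments. The second makes it smooth and convex near a point of that segment. The third creates there a nondegenerate zero of the curvature, at which an island can be opened.

\paragraph{Related work}
Analytic metrics have analytic local isometric immersions, and smooth metrics have smooth ones near points where $K\ne0$. Lin obtained local immersions of any finite smoothness when $K\ge0$ \cite{Lin85} and when $dK\ne0$ \cite{Lin86}; further positive results are collected in \cite{HH06}. At low regularity, every smooth metric on a closed disc has $C^{1,\alpha}$ isometric immersions for $\alpha<1/3$ \cite{CHI25}.

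In the negative direction, Pogorelov \cite{Pog71} found a $C^{2,1}$ metric without local $C^2$ isometric immersions; see also \cite{NY08}. Nadirashvili and Yuan announced a smooth metric without local $C^3$ isometric immersions in the preprint \cite{NY02}, and Khuri \cite{Khu07} proved related non-solvability results for Monge--Amp\`ere equations. The closest result is the recent preprint \cite{OAI26}, which constructs a smooth metric, Euclidean to infinite order at the origin, without \emph{smooth} local isometric immersions. Theorem~\ref{thm:local} goes further in two respects.
\begin{enumerate}
\item \textbf{Regularity.} It excludes all classical immersions, and also those whose second fundamental form is merely square integrable.
\item \textbf{Energy.} The excluded class is the one in which sequences of energy $O(h^2)$ have their limits. This gives Corollary~\ref{cor:energy}, which does not follow from the absence of smooth immersions.
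\end{enumerate}

Several ideas are borrowed. The use of a closed curve along which the immersion cannot be degenerate, together with accumulating perturbations, is in the spirit of \cite{NY02,Khu07}. That a hyperbolic pocket inside an elliptic region is overdetermined is Morawetz's discovery for transonic flow \cite{Mor56}, and dilation multipliers for linear equations of mixed type appear in \cite{LMP07}. Uniqueness through a Pohozaev identity is familiar in elasticity from \cite{KnS84}. The partial Legendre transform is a standard tool for degenerate Monge--Amp\`ere equations \cite{Gua97,DS09}, and Appendix~\ref{sec:appB} adapts the energy method of \cite{KN67}.

\paragraph{Structure of the paper}
Section~\ref{sec:prelim} collects facts on finite-bending immersions and states two lemmas on the degenerate elliptic Darboux equation, which are proved in the appendices. Theorem~\ref{thm:disc} is proved in Section~\ref{sec:disc}. Theorem~\ref{thm:local} and Corollary~\ref{cor:energy} are deduced in Section~\ref{sec:local}. Section~\ref{sec:discussion} contains comments and open questions.

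%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{sec:prelim}

\subsection{General notations}

We write $\nabla$, $\Delta$ and $K_g$ for the Levi-Civita connection, the Laplacian and the Gauss curvature of a metric $g$. Coordinate derivatives are denoted by $D$ or by subscripts. For a symmetric $2$-tensor $H$ we set $\det_gH=\det H/\det g$. For a symmetric matrix $H$,
\[
\cof H\,(Du,Du)=H_{yy}u_x^2-2H_{xy}u_xu_y+H_{xx}u_y^2 .
\]
We use the formula $K_{e^{2\phi}g}=e^{-2\phi}(K_g-\Delta\phi)$. The positive constants $C,c$ may change from line to line. Convergence in $C^\infty_\loc$ includes the assertion that, near any given compact set, all but finitely many terms are smooth.

\subsection{Finite-bending isometric immersions}

A finite-bending isometric immersion is locally Lipschitz, and by the trace theorem it preserves the length of every smooth curve. Almost everywhere,
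\[
\nabla^2f=b_f\otimes\hn_f,\qquad \det\nolimits_g b_f=K_g .
\]
The Gauss equation holds at this regularity because $f_{xx}\cdot f_{yy}-|f_{xy}|^2$ is a linear combination of second derivatives of the entries of $f^*\euc$, and this identity passes to $W^{2,2}$ limits. For a unit vector $\ba\in\R^3$, the \emph{height function} $v=f\cdot\ba$ satisfies
\[
\nabla^2v=(\hn_f\cdot\ba)\,b_f,\qquad (\hn_f\cdot\ba)^2=1-|\nabla v|^2 .
\]
It therefore solves the \emph{Darboux equation}
\begin{equation}\label{eq:Darboux}
\cD_g(v):=\det\nolimits_g\nabla^2v-K_g\,(1-|\nabla v|^2)=0 .
\end{equation}

Fix $\Lambda>0$. For a smooth metric $g$ on $\overline\DD$, let $\cS(g)$ be the set of finite-bending isometric immersions of $(\DD,g)$ with $f(0)=0$ and $\cB(f)\le\Lambda$. Weak compactness in $W^{2,2}$ and lower semicontinuity give the following.

\begin{lemma}\label{lem:compact}
If $g_n\to g$ in $C^2(\overline\DD)$ and $f_n\in\cS(g_n)$, then a subsequence of $f_n$ converges uniformly, and weakly in $W^{2,2}$, to some $f\in\cS(g)$.
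\end{lemma}

From now on, $f_n\to f$ refers to this situation and this convergence. In particular, $\cS(g)$ is compact in the uniform topology.

\subsection{Regions of positive curvature}

We quote two known results. The first is due to Hornung and Vel\v ci\'c \cite{HV18}. The second is Heinz's interior estimate \cite{Hei62}, \cite[Ch.~10]{Sch90}, followed by Schauder estimates.

\begin{theorem}\label{thm:elliptic}
Let $g$ be a smooth metric with $K_g>0$ on an open set $V$.
\begin{enumerate}
\item[(i)] Every finite-bending isometric immersion $f$ of $(V,g)$ is smooth in $V$.
\item[(ii)] On each compact subset of $V$, each derivative of $f$ is bounded in terms of $\int|\operatorname{tr}_gb_f|\,\Vol_g$, local bounds for finitely many derivatives of $g$, and local positive lower bounds for $g$ and $K_g$.
\end{enumerate}
In particular, if $f_n\to f$ and $g_n\to g$ in $C^\infty_\loc(V)$, then $f_n\to f$ in $C^\infty_\loc(V)$.
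\end{theorem}

When the curvature vanishes on a null set, we still control the normals.

\begin{lemma}\label{lem:normal}
Suppose that $f_n\to f$ and that $K_{g_n}>0$ almost everywhere in an open set $V\subset\DD$. Then the normals $\hn_{f_n}$ are continuous in $V$ and converge to $\hn_f$ locally uniformly.
\end{lemma}

\begin{proof}
The normals are bounded in $W^{1,2}$ and converge in $L^2$, so it suffices to prove equicontinuity. Fix $z\in V$ and a small $\delta>0$, and write $\hn=\hn_{f_n}$. By the Courant--Lebesgue argument there is a set of radii $r\in(\delta,\sqrt\delta)$ of positive measure for which $\hn(\partial B_r(z))$ lies in an open spherical cap of radius $C|\log\delta|^{-1/2}$. Choose a continuous $\chi:S^2\to[0,1]$ that vanishes exactly on the closure of the cap and has $\int\chi>2\pi$. The Jacobian of $\hn$ is $K_{g_n}$, and smooth maps into $S^2$ are dense in $W^{1,2}$ in two dimensions \cite{SU83}. Hence, for almost every such $r$, the degree formula shows that
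\[
\int_{B_r(z)}\chi(\hn)\,K_{g_n}\,\Vol_{g_n}
\]
is an integer multiple of $\int\chi$. It lies in $[0,2\pi)$ for small $\delta$, so it vanishes. Thus $\hn$ maps almost all of $B_\delta(z)$ into the closed cap.
\end{proof}

\paragraph{Convex height functions}
If a height function satisfies $\nabla^2v\ge0$ almost everywhere in a disc, then $v+C|z|^2$ is convex there, with $C$ depending only on the metric. Moreover, $v$ is $C^1$. Indeed, at a point where a convex function is not differentiable, the oscillation of its gradient on all small circles is bounded below, which is impossible for a gradient in $W^{1,2}$. Finally, uniform convergence of differentiable convex functions to a $C^1$ function implies convergence in $C^1_\loc$.

\subsection{Two lemmas on the degenerate Darboux equation}

The first lemma concerns the metric
\begin{equation}\label{eq:modelmetric}
dx^2+\cos^2(\gamma xy)\,dy^2,\qquad\gamma>0,
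\end{equation}
on an open rectangle $Q=I\times(-a,a)$ on which $|\gamma xy|\le1$. Its curvature is $\gamma^2y^2$, and $\nabla^2v(\partial_x,\partial_x)=v_{xx}$. We call $v\in C^1(Q)$ a \emph{convex solution} if $|\nabla v|<1$ in $Q$ and if, for $y\ne0$, it is smooth, solves \eqref{eq:Darboux} and satisfies $\nabla^2v>0$.

\begin{lemma}\label{lem:line}
Let $v$ be a convex solution.
\begin{enumerate}
\item[(i)] If $v(\cdot,0)$ is not affine, there is a point of $I\times\{0\}$ near which $v$ is smooth and $v_{xx}>0$.
\item[(ii)] Suppose that $v$ is smooth and $v_{xx}>0$ in $Q$. If convex solutions $v_n$ converge to $v$ in $C^1_\loc(Q)$ and in $C^\infty_\loc(Q\setminus\{y=0\})$, then they converge in $C^\infty_\loc(Q)$.
\end{enumerate}
\end{lemma}

The second lemma solves the Dirichlet problem near a smooth function that satisfies
\begin{equation}\label{eq:regular}
\nabla^2v\ge0,\qquad\nabla^2v(\partial_x,\partial_x)>0,\qquad|\nabla v|<1 .
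\end{equation}

\begin{lemma}\label{lem:Dirichlet}
Let $B$ be a smoothly bounded compact domain in the $(x,y)$-plane. Let $g$ be a smooth metric on $B$ with $K_g\ge0$, and let $v\in C^\infty(B)$ satisfy \eqref{eq:Darboux} and \eqref{eq:regular}. Let $\nu\ge0$ be smooth, and suppose that all zeros of $K_g+\nu$ are interior points of $B$ on the line $y=0$. Let $g_n\to g$ and $\varphi_n\to v$ in $C^\infty(B)$, with $K_{g_n}\ge K_g/2$. Then for large $n$ the problem
\[
\cD_{g_n}(w)+\nu\,\Delta(w-\varphi_n)=0,\qquad\nabla^2w+\nu g_n\ge0,\qquad w|_{\partial B}=\varphi_n,
\]
with derivatives taken in the metric $g_n$, has exactly one solution $w_n$ in $W^{2,2}\cap C^1(B)$. This solution is smooth, and $w_n\to v$ in $C^\infty(B)$.

Moreover, let $L_n$ be the linearization of the equation at $w_n$. If $\phi_n$ is bounded in $C^\infty(B)$, then the problems $L_n\psi_n=\phi_n$, $\psi_n|_{\partial B}=0$, have solutions that are bounded in $C^\infty(B)$.
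\end{lemma}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem~\ref{thm:disc}}\label{sec:disc}

Fix $k$ and $\Lambda$. We perturb $\euc$ four times and arrive at a metric for which $\cS$ is empty. Each perturbation is compactly supported in $\DD$ and can be taken arbitrarily small in $C^k$. If $\cS$ becomes empty earlier, we stop. There are six steps.
\begin{description}
\item[\normalfont\emph{Step I}:] We force every immersion to bend along one of three segments.
\item[\normalfont\emph{Step II}:] We insert the metric \eqref{eq:modelmetric} along the segments. Every immersion is then smooth and convex on one of finitely many discs.
\item[\normalfont\emph{Step III}:] We create a nondegenerate zero of the curvature in each disc and keep this property.
\item[\normalfont\emph{Step IV}:] At each zero we open an island of negative curvature containing a concentrated source. Assuming that immersions exist, we construct a smooth comparison function.
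\item[\normalfont\emph{Step V}:] We bound the difference between the height function and the comparison function from above.
\item[\normalfont\emph{Step VI}:] We test along a characteristic and reach a contradiction.
\end{description}

\bigskip
\noindent\emph{Step I: Three segments that cannot all be straight.}
\medskip

Choose $\phi\in C_c^\infty(\DD)$ with $\phi=\log|z|$ for $\frac18\le|z|\le\frac34$, and set $g^{(1)}=e^{2\alpha\phi}\euc$ for a small $\alpha>0$. On this annulus, $g^{(1)}$ is a flat cone of total angle $2\pi(1+\alpha)$. Three equally spaced points on $|z|=\frac12$ are the vertices of an equilateral geodesic triangle whose sides lie in the annulus. Its angles are $\frac\pi3(1-2\alpha)$.

No $f\in\cS(g^{(1)})$ is an affine function of arclength on all three sides. Otherwise their image would be a Euclidean equilateral triangle with the same side length. Its angles are $\pi/3$, so $f$ would increase distances near a vertex.

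By Lemma~\ref{lem:compact}, the same is true after a sufficiently short piece is removed from both ends of each side. We obtain three disjoint compact segments. Near each of them we choose coordinates $(x,y)$ in which $g^{(1)}=dx^2+dy^2$ and the segment lies on $y=0$. Applying Lemma~\ref{lem:compact} again, we find that if $g$ is sufficiently $C^2$-close to $g^{(1)}$, then every $f\in\cS(g)$ is a non-affine function of $x$ on one of the segments.

\bigskip
\noindent\emph{Step II: Every immersion is regular on one of finitely many discs.}
\medskip

Near each segment, replace the metric by
\[
dx^2+\big(1+\chi\,(\cos(\gamma xy)-1)\big)^2dy^2,
\]
where $\chi$ is a cutoff function equal to $1$ on an open rectangle around the segment. Fix $\gamma>0$ so small that the conclusion of Step~I applies to the resulting metric $g^{(2)}$. On the three rectangles, $g^{(2)}$ is the metric \eqref{eq:modelmetric}.

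In Steps II and III, a \emph{disc} is a closed coordinate disc inside one of these rectangles, centered on $y=0$. An immersion is \emph{regular} on a disc $B$ if one of its height functions is smooth and satisfies \eqref{eq:regular} in a neighborhood of $B$.

\begin{proposition}\label{prop:stable}
Let $f\in\cS(g^{(2)})$ be regular on $B$, with height function $v=f\cdot\ba$. Let $g_n\to g^{(2)}$ in $C^\infty$. Suppose that in a fixed neighborhood of $B$ we have $K_{g_n}\ge K_{g^{(2)}}/2$, and $g_n=g^{(2)}$ outside a fixed compact set $A$. Let $f_n\in\cS(g_n)$, $f_n\to f$, and $v_n=f_n\cdot\ba$. Then there is an open set $B'\supset B$ on which, for large $n$, $v_n$ is $C^1$ and $\nabla^2v_n\ge0$, and
\[
v_n\to v\qquad\text{in }C^\infty_\loc\big(B'\setminus(A\cap\{y=0\})\big).
\]
\end{proposition}

\begin{proof}
Let $B'$ be the interior of a slightly larger disc. By Lemma~\ref{lem:normal} and \eqref{eq:regular}, $\hn_{f_n}\cdot\ba\ne0$ on $B'$ for large $n$. By Theorem~\ref{thm:elliptic}, $v_n\to v$ in $C^\infty_\loc$ on both components of $B'\setminus\{y=0\}$. On each component $\det\nabla^2v_n>0$, and $\nabla^2v_n$ is positive definite at some point, hence at every point. The remarks on convex height functions show that $v_n\in C^1(B')$ and that $v_n\to v$ in $C^1_\loc(B')$. Lemma~\ref{lem:line}(ii) now applies near every point of $B'\cap\{y=0\}$ outside $A$.
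\end{proof}

\begin{proposition}\label{prop:discs}
There are finitely many pairwise disjoint discs $B_i$ such that every $f\in\cS(g^{(2)})$ is regular on one of them.
\end{proposition}

\begin{proof}
Let $f\in\cS(g^{(2)})$. By Step~I there is a point $z_0=(x_0,0)$ of a segment such that $f(\cdot,0)$ is not affine in any neighborhood of $x_0$. By Lemma~\ref{lem:normal}, $\hn_f$ is continuous near $z_0$. Set $\ba=\hn_f(z_0)$ and $v=f\cdot\ba$, and take a rectangle $Q$ centered at $z_0$ on which $\hn_f\cdot\ba\ge\frac12$.

On each half of $Q\setminus\{y=0\}$, the function $v$ is smooth, $\nabla^2v$ is definite, and $|f_{xx}|\le2|v_{xx}|$. Since $v_{xx}$ has a fixed sign on each half,
\[
|f(x+s,y)+f(x-s,y)-2f(x,y)|\le2\,|v(x+s,y)+v(x-s,y)-2v(x,y)| .
\]
Letting $y\to0$ shows that $v(\cdot,0)$ is not affine. It follows that $\nabla^2v$ has the same sign on the two halves, since otherwise $v(\cdot,0)$ would be both convex and concave. After replacing $\ba$ by $-\ba$ if necessary, $v$ is a convex solution in $Q$. By Lemma~\ref{lem:line}(i), $f$ is regular on some disc.

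By Proposition~\ref{prop:stable} with $A=\emptyset$, regularity on a given disc is an open condition in the compact set $\cS(g^{(2)})$. So finitely many discs suffice. Regularity passes to smaller discs, and therefore we may take them disjoint.
\end{proof}

\bigskip
\noindent\emph{Step III: Nondegenerate zeros of the curvature.}
\medskip

Let $z_i=(x_i,0)$ be the center of $B_i$. Let $\phi$ be a smooth function, compactly supported in the union of the interiors of the discs, of the form
\[
\phi=-\tfrac12\,m_i(x)\,y^2\chi_i(y)\qquad\text{on }B_i .
\]
Here $m_i\ge0$, $m_i=(x-x_i)^2$ near $x_i$, and $\chi_i=1$ near $0$. For the metric \eqref{eq:modelmetric} we have $-\Delta\phi=m_i(x)+O(y^2)$. Hence, for small $\mu>0$, the curvature of $e^{2\mu\phi}g^{(2)}$ vanishes at $z_i$ and is at least $\frac12(\gamma^2y^2+\mu m_i(x))$ on $B_i$. Thus $z_i$ is a nondegenerate minimum of the curvature, with value zero.

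\begin{proposition}\label{prop:zeros}
For small $\mu>0$, every element of $\cS(e^{2\mu\phi}g^{(2)})$ has a height function that is smooth and satisfies \eqref{eq:regular} near one of the points $z_i$.
\end{proposition}

\begin{proof}
Otherwise there are $\mu_n\to0$ and counterexamples $f_n\to f\in\cS(g^{(2)})$. The limit is regular on some $B=B_i$, and Proposition~\ref{prop:stable} applies with $A=B\cap\supp\phi$. Choose a smooth $\nu\ge0$ that is positive on $\partial B$ and vanishes near $A$. Choose a cutoff function $\theta$ that equals $1$ on $\supp\nu$ and vanishes near $A$. Then
\[
\varphi_n=\theta v_n+(1-\theta)v\to v\qquad\text{in }C^\infty(B).
\]
Since $\nu\,\Delta(v_n-\varphi_n)=0$, the function $v_n$ solves the problem in Lemma~\ref{lem:Dirichlet}. By uniqueness, $v_n$ is smooth and converges to $v$ in $C^\infty(B)$. As $\nabla^2v_n\ge0$, it satisfies \eqref{eq:regular} for large $n$, a contradiction.
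\end{proof}

Fix such a $\mu$. In the rest of this section $g=e^{2\mu\phi}g^{(2)}$.

\bigskip
\noindent\emph{Step IV: The island, the source and the comparison function.}
\medskip

Let $\zeta$ be normal coordinates for $g$ at $z_i$. Since $K_g$ and $dK_g$ vanish at $z_i$, we have $g=\euc+O(|\zeta|^4)$. Fix a cutoff function $\chi$ with small support, equal to $1$ near $z_i$, and a function $\beta\in C_c^\infty(\R^2)$ with $\int\beta=1$. For small $\rho>0$ define, simultaneously near all the points $z_i$,
\begin{equation}\label{eq:island}
g_\rho=e^{\rho^2\chi|\zeta|^2/2}\,g,\qquad
\hat g_\rho=e^{2t\sigma^2\beta(\zeta/\sigma)}\,g_\rho,\qquad
\sigma=\rho^{12},\quad t=\sigma^k .
\end{equation}
Then $K_{g_\rho}(z_i)=-\rho^2$. As $\rho\to0$, $\hat g_\rho\to g$ in $C^k$, and in $C^\infty_\loc$ away from the points $z_i$. It remains to show that $\cS(\hat g_\rho)$ is empty for small $\rho$.

Suppose instead that there are $\rho=\rho_n\to0$ and $f_n\in\cS(\hat g_{\rho_n})$. We may assume that $f_n\to f\in\cS(g)$. Let $v=f\cdot\ba$ and $z_i$ be given by Proposition~\ref{prop:zeros}, and set $v_n=f_n\cdot\ba$. By Theorem~\ref{thm:elliptic}, $v_n\to v$ in $C^\infty_\loc$ in a punctured neighborhood of $z_i$. Near $z_i$ itself we will use only that the $v_n$ are uniformly Lipschitz, belong to $W^{2,2}$, and solve the Darboux equation almost everywhere.

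\paragraph{A normal form}
For an invertible matrix $M$ and a linear function $\lambda$, put
\[
\Pi(z)=\frac{Mz}{1+\lambda(z)},\qquad\tilde w=(1+\lambda)\,w\circ\Pi .
\]
Direct differentiation gives
\begin{equation}\label{eq:projective}
D^2\tilde w=(1+\lambda)\,D\Pi^T\,(D^2w\circ\Pi)\,D\Pi .
\end{equation}
In the coordinates $\zeta$, the matrix $D^2v(0)$ is nonnegative of rank one, and $\det D^2v=q+O(|\zeta|^3)$ for a positive definite quadratic form $q$. Choose $M$ such that, in the new linear coordinates $z=(x,y)$, the quadratic part of $v$ is $x^2/2$ and $q$ is diagonal. Since $\det D^2v$ has no linear term, the cubic part $P_3$ of $v$ satisfies $\partial_y^2P_3=0$. So $P_3=\frac12x^2\lambda(z)$ for a linear function $\lambda$. With this choice of $\lambda$ the cubic part cancels, and
\begin{equation}\label{eq:normalform}
\tilde v=\text{affine}+\tfrac12x^2+P_4+O(|z|^5),\qquad\partial_y^2P_4=q_1x^2+q_2y^2,\qquad q_1,q_2>0,
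\end{equation}
where $P_4$ is homogeneous of degree four. Let $B=\Pi(\{|z|\le r\})$, with a small $r>0$ to be fixed in Step~V.

\paragraph{The comparison function}
We apply Lemma~\ref{lem:Dirichlet} on $B$, in the coordinates of Step~II, with the fixed metric $g$ and with $\nu=0$. We take $\varphi_n=\theta v_n+(1-\theta)v$, where $\theta=1$ near $\partial B$ and $\theta=0$ near $z_i$. This gives smooth solutions $w_n\to v$ of $\cD_g(w_n)=0$ with $\nabla^2w_n\ge0$ and $w_n=v_n$ on $\partial B$.

The metric $g_\rho$ depends smoothly on $\rho^2$. Let $N=6(k+3)$ and look for
\[
\bv_n=w_n+\sum_{j=1}^N\rho^{2j}\psi_{j,n},\qquad\psi_{j,n}|_{\partial B}=0 .
\]
The coefficient of $\rho^{2j}$ in $\cD_{g_\rho}(\bv_n)$ is $L_n\psi_{j,n}$ plus a smooth expression in the preceding functions and their derivatives. By Lemma~\ref{lem:Dirichlet}, we can make these coefficients vanish successively, with $\psi_{j,n}$ bounded in $C^\infty(B)$. Therefore
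\begin{equation}\label{eq:approx}
\cD_{g_\rho}(\bv_n)=O(\rho^{2N})=O(t\sigma^3),\qquad\bv_n=v_n\ \text{ on }\partial B .
\end{equation}

Since $w_n\to v$ smoothly, there are maps $\Pi_n\to\Pi$ that bring $w_n$ to the form \eqref{eq:normalform}, with coefficients converging to those of $v$. We transform all functions by $\Pi_n$ and drop the tildes. We write $w$ and $\bv$ for $w_n$ and $\bv_n$, and $B$ for $\Pi_n^{-1}(B)$, which converges smoothly to the disc of radius $r$.

Until $r$ is fixed, the constants $C,c$ and those in $O(\cdot)$ are independent of $r$ and $n$, while $O_r(\cdot)$ and $o(1)$ may depend on $r$. All estimates are for $n$ large, depending on $r$.

We have $\bv=w+O_r(\rho^2)$ in $C^5(B)$. The Christoffel symbols of $g_\rho$ vanish at $\zeta=0$, so \eqref{eq:projective} and \eqref{eq:approx} give the first of the inequalities
\begin{equation}\label{eq:hyperbolic}
\det D^2\bv(0)\le-c\rho^2,\qquad\bv_{yy}(0)\le-c\rho^2 .
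\end{equation}
The second follows from the first, because $\bv_{xx}(0)\to1$ and $\bv_{xy}(0)=O_r(\rho^2)$.

\paragraph{The equation for the difference}
Set $\omega=(|z|^2+\rho^2)^{1/2}$. By \eqref{eq:island} and $t\le\sigma^2$, the curvature of $\hat g_\rho$ is $O(\omega^2)$, and its Christoffel symbols in the coordinates $\zeta$ satisfy $|D^j\Gamma|\le C\omega^{3-j}$ for $j\le2$. By \eqref{eq:projective}, up to a factor that is bounded in $C^1$ and bounded below by a positive constant, $\cD_{\hat g_\rho}$ becomes
\[
\cN(\psi)=\det(D^2\psi-\cA\psi)-R(z,\psi,D\psi),\qquad\cA\psi=A_0\psi+A_1\psi_x+A_2\psi_y .
\]
Here $R$ is a quadratic polynomial in $(\psi,D\psi)$ with coefficients $O(\omega^2)$, and the $A_l$ are symmetric matrices with
\begin{equation}\label{eq:Al}
|D^jA_l|\le C\omega^{3-j},\qquad j\le2 .
\end{equation}

Passing from $g_\rho$ to $\hat g_\rho$ changes the Christoffel symbols by $O(t\sigma)$ and the curvature by $-t(\Delta\beta)(\zeta/\sigma)+O(t\sigma)$, and only where $|\zeta|\le C\sigma$. Here $\Delta\beta$ is the Euclidean Laplacian. So by \eqref{eq:approx} the residual $\varrho=\cN(\bv)$ is
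\begin{equation}\label{eq:residual}
\varrho=t\,\Theta(z/\sigma)+O(t\sigma)\,\mathbf 1_{\{|z|\le C\sigma\}}+O_r(t\sigma^3),\qquad\Theta(z)=c_n\,(\Delta\beta)(M_nz),
\end{equation}
with $c\le c_n\le C$ and $M_n\to M$. Integrating by parts and using $\int\beta=1$, we get
\begin{equation}\label{eq:moments}
\int\Theta=0,\qquad\int\Theta(z)\,(\xi\cdot z)^2\,dz\ge c\quad\text{for every unit vector }\xi .
\end{equation}

Finally, let $u=v_n-\bv$. Then $u\in W^{2,2}(B)$, $|u|+|Du|\le C$, and $u=0$ on $\partial B$. Near $\partial B$, $u$ is smooth and tends to zero in $C^2$. Expanding $\cN(\bv+u)=0$ gives
\begin{equation}\label{eq:difference}
\cof(D^2\bv-\cA\bv):D^2u+\det D^2u-\cof(\cA u):D^2u=-\varrho+O(\omega^2)\,(|u|+|Du|).
\end{equation}

\bigskip
\noindent\emph{Step V: The Pohozaev inequality.}
\medskip

\begin{proposition}\label{prop:Pohozaev}
If $r$ is small enough, then $\|Du\|_{L^2(B)}=O_r(\rho^{-2}t\sigma^2)$.
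\end{proposition}

\begin{proof}
Let $X=8x\,\partial_x+y\,\partial_y$ and $Y=X-3$. We multiply \eqref{eq:difference} by $Yu+\kappa u$ and integrate over $B$. The function $\kappa$ will be chosen below and will satisfy
\begin{equation}\label{eq:kappa}
|\kappa|\le C|z|,\qquad|D^j\kappa|\le C\omega^{4-j}\quad(j\le2).
\end{equation}
All integrations by parts are justified by mollifying $u$ away from $\partial B$: the second derivatives converge in $L^2$, and the first derivatives converge boundedly almost everywhere. Set
\[
E=\int_B\big(u_y^2+\omega^2u_x^2\big)+r^3\int_{\partial B}|Du|^2 ,
\]
and write $F\simeq F'$ if $\big|\int_B(F-F')\big|\le(Cr+o(1))\,E$.

\emph{The principal term.} Let $a=\cof D^2\bv$, which is divergence free, and let $\bn$ be the outer normal of $B$. Since $u=0$ on $\partial B$,
\begin{equation}\label{eq:Rellich}
\int_B(a:D^2u)\,Yu=\frac12\int_B a'(Du,Du)+\frac12\int_{\partial B}(X\cdot\bn)\,a(\bn,\bn)\,|Du|^2,
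\end{equation}
where $a'=Xa+(\Div X+6)\,a-DX\,a-a\,DX^T$. Comparing entries shows that $a'=\cof H$ with $H=D^2(Y\bv)$, that is,
\[
H_{xx}=(X+13)\bv_{xx},\qquad H_{xy}=(X+6)\bv_{xy},\qquad H_{yy}=(X-1)\bv_{yy}.
\]
The normal form \eqref{eq:normalform} of $w$ and the estimate $\bv=w+O_r(\rho^2)$ give
\begin{align*}
H_{xx}&=13+O(r^2)+o(1),\qquad H_{xy}=O(|z|^2)+O_r(\rho^2),\\
H_{yy}&=15q_1x^2+q_2y^2-\bv_{yy}(0)+O(|z|^3)+O_r(\rho^2|z|).
\end{align*}
By \eqref{eq:hyperbolic}, $H_{yy}\ge c\omega^2$ for small $r$, while $|H_{xy}|\le(Cr+o(1))\omega$. On $\partial B$ we have $X\cdot\bn\ge r/2$, and $a(\bn,\bn)\ge cr^2$ because $\det D^2\bv\ge cr^2$ there. Thus the right-hand side of \eqref{eq:Rellich} is at least $cE$.

\emph{The determinant.} Let $J=u_x^2u_{yy}$. Modulo divergences of cubic polynomials in $Du$,
\begin{equation}\label{eq:monomials}
u_y^2u_{xx}\equiv J,\qquad u_xu_yu_{xy}\equiv-\tfrac12J,
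\end{equation}
and each of the six remaining monomials $u_lu_mu_{ij}$ other than $J$ is $\equiv0$. We write $\det D^2u\,dx\wedge dy=du_x\wedge du_y$ and integrate by parts, obtaining
\[
xu_x\det D^2u\simeq-\tfrac12J,\qquad yu_y\det D^2u\simeq-\tfrac12J,\qquad u\det D^2u\simeq-\tfrac32J .
\]
The only errors here are boundary integrals of $O(|Du|^2(|Du|+|D^2u|))$, which are $o(1)E$. Since $8+1-3\cdot3=0$, it follows that
\[
(Yu)\det D^2u\simeq0 .
\]

\emph{Lower-order terms.} We have $\omega\le Cr$ and $\|u\|_{L^2}\le Cr\|u_y\|_{L^2}$, so
\begin{equation}\label{eq:negligible}
O(\omega^2)\,(|u|+|Du|)\,(|u|+r|Du|)\simeq0 .
\end{equation}
This disposes of the last term of \eqref{eq:difference}. Call a function $\eta$ \emph{small} if $|\eta|\le C\omega^3$ and $|D\eta|\le C\omega^2$. For small $\eta$,
\begin{equation}\label{eq:small}
\eta\,u\,u_{ij}\simeq\eta\,u^2u_{ij}\simeq\eta\,u\,u_l\,u_{ij}\simeq\eta\,(Xu)\,u_{ij}\simeq0 .
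\end{equation}
To see this, integrate by parts once, using in the last two cases the identity
\[
2u_lu_{ij}=\partial_i(u_lu_j)+\partial_j(u_lu_i)-\partial_l(u_iu_j).
\]
As $|u|+|Du|\le C$, the resulting integrands have the form \eqref{eq:negligible}. Only the last case has a boundary term, and it is at most $Cr^4\int_{\partial B}|Du|^2$.

By \eqref{eq:Al}, \eqref{eq:kappa} and \eqref{eq:small},
\[
\kappa u\,(a:D^2u)\simeq0,\qquad(Yu+\kappa u)\,\cof(\cA\bv):D^2u\simeq0 .
\]
In the product of $Yu+\kappa u$ and $\cof(\cA u):D^2u$, the only terms not covered by \eqref{eq:small} are $\eta\,u_l\,(Xu)\,u_{ij}$, with $\eta$ an entry of $A_1$ or $A_2$. We reduce them by \eqref{eq:monomials}, making errors $O(\omega^3)|Du|^3\simeq0$ and boundary errors $o(1)E$. Hence
\[
(Yu+\kappa u)\,\cof(\cA u):D^2u\simeq\kappa_0J,
\]
where $\kappa_0$ is a sum of entries of $A_1$ and $A_2$ multiplied by fixed linear functions of $z$. It does not depend on $\kappa$. Next,
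\[
\int_B\kappa u\,du_x\wedge du_y=-\int_B\kappa u_x\,du\wedge du_y-\int_Bu\,u_x\,d\kappa\wedge du_y .
\]
The derivatives of $\kappa$ are small, so \eqref{eq:monomials} and \eqref{eq:small} give $\kappa u\det D^2u\simeq-\frac32\kappa J$. We now choose $\kappa=-\frac23\kappa_0$. It satisfies \eqref{eq:kappa} by \eqref{eq:Al}, and the two multiples of $J$ cancel.

\emph{Conclusion.} Fix $r$ so small that the errors are absorbed by $cE$; from now on constants may depend on $r$. We have proved that
\[
\rho^2\|Du\|_{L^2}^2\le E\le C\,\Big|\int_B\varrho\,(Xu+\kappa u-3u)\Big| .
\]
By \eqref{eq:residual}, both $\varrho-t\Theta(\cdot/\sigma)$ and $|z|\,t\Theta(z/\sigma)$ have $L^2$ norm at most $Ct\sigma^2$. Since $\Theta$ has mean zero, the Poincar\'e inequality on $\{|z|\le C\sigma\}$ gives $\big|\int t\Theta(z/\sigma)\,u\big|\le Ct\sigma^2\|Du\|_{L^2}$. As $|X|+|\kappa|\le C|z|$, the right-hand side above is at most $Ct\sigma^2\|Du\|_{L^2}$.
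\end{proof}

\bigskip
\noindent\emph{Step VI: Testing along a characteristic.}
\medskip

Let $\tilde a=\cof(D^2\bv-\cA\bv)$. This matrix is bounded in $C^1$, and $\det\tilde a(0)<0$ by \eqref{eq:hyperbolic} and \eqref{eq:Al}. So there are orthonormal linear coordinates $(s_1,s_2)$ in which $\tilde a^{22}(0)=0$. In these coordinates
\[
\tilde a(0):D^2u=\partial_1\big(\tilde a^{11}(0)\,\partial_1u+2\tilde a^{12}(0)\,\partial_2u\big).
\]
Choose $\chi_1,\chi_2\in C_c^\infty(\R)$ with $\chi_1=1$ near $0$ and $\chi_2(s)=s^2$ on a sufficiently large fixed interval. Define
\[
\varphi=\chi_1(s_1/\sigma^{1/2})\,\chi_2(s_2/\sigma).
\]
Its support has area at most $C\sigma^{3/2}$, and $|z|\le C\sigma^{1/2}$ on it. Therefore
\[
\|\varphi\|_{L^2}+\|\partial_1\varphi\|_{L^2}+\big\||z|\,D\varphi\big\|_{L^2}\le C\sigma^{1/4},\qquad\|\varphi\|_{C^2}\le C\sigma^{-2}.
\]
We multiply \eqref{eq:difference} by $\varphi$ and integrate by parts. Splitting $\tilde a=\tilde a(0)+(\tilde a-\tilde a(0))$, we see that the first term contributes at most $C\sigma^{1/4}\|Du\|_{L^2}$, and so does the last one. The two quadratic terms contribute at most $C\sigma^{-2}\|Du\|_{L^2}^2$, where for the determinant we use
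\[
\int\varphi\det D^2u=-\frac12\int\cof D^2\varphi\,(Du,Du).
\]
On the other hand, $\int\varrho\,\varphi\ge ct\sigma^2-Ct\sigma^3$ by \eqref{eq:residual} and \eqref{eq:moments}. Proposition~\ref{prop:Pohozaev} now yields
\[
c\,t\sigma^2\le C\,t\sigma^2\big(\sigma+\sigma^{1/4}\rho^{-2}+t\rho^{-4}\big).
\]
Since $\sigma=\rho^{12}$ and $t\le\sigma^2$, the parenthesis tends to zero, which is a contradiction. Thus $\cS(\hat g_\rho)$ is empty for small $\rho$, and Theorem~\ref{thm:disc} is proved. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proofs of Theorem~\ref{thm:local} and Corollary~\ref{cor:energy}}\label{sec:local}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
The set $\cG_\cZ$ is a $G_\delta$ subset of a Fr\'echet space, so it is a Baire space. Let $V$ be an open disc with rational center and radius that meets $\cZ$, and let $\Lambda$ be a positive integer. Let $\mathcal F_{V,\Lambda}$ be the set of $g\in\cG_\cZ$ for which $(V,g)$ has a finite-bending isometric immersion with $\cB\le\Lambda$. It is closed by Lemma~\ref{lem:compact}. It suffices to show that it has empty interior.

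Let $g\in\cG_\cZ$ and $z\in V\cap\cZ$. Since $g-\euc$ vanishes to infinite order at $z$, cutting it off near $z$ approximates $g$ in $\cG_\cZ$ by metrics that are Euclidean near $z$. As $\cZ$ is nowhere dense, each such metric is Euclidean on a closed disc contained in $V\setminus\cZ$. On this disc we insert a rescaled copy of a metric from Theorem~\ref{thm:disc}. Since $k$ and $\e$ are arbitrary, the change can be made arbitrarily small in $C^\infty$. The bending energy is scale invariant, so the new metric is not in $\mathcal F_{V,\Lambda}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:energy}]
Lewicka and Pakzad \cite{LP11} proved that if $E_h(F_h)\le Ch^2$ along a sequence $h\to0$, then $(\Omega,g)$ has a $W^{2,2}$ isometric immersion. This gives the assertion for $E_h$.

For $f\in\Imm_2(\Omega;\R^3)$, consider the normal extension $F(z,t)=f(z)+t\,\hn_f(z)$, as in \cite{AKM22}. Then
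\[
\dist(dF,\SO(G,\euc))\le\dist(df,O(g,\euc))+|t|\,|d\hn_f| .
\]
Since $d\hn_f=-df\circ S_f$, we also have
\[
|d\hn_f|\le|df\circ(S-S_f)|+C\big(1+\dist(df,O(g,\euc))\big).
\]
Hence $E_h(F)\le C(\E_h(f)+h^2)$ for $h\le1$, which gives the assertion for $\E_h$. An isometric $f\in\Imm_2(\Omega;\R^3)$ would have $\E_h(f)=O(h^2)$, so none exists.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Discussion}\label{sec:discussion}

\paragraph{Analytic reference metrics}
By Lemma~\ref{lem:compact}, the absence of immersions with $\cB\le\Lambda$ is an open condition on the metric in $C^2(\overline\DD)$. So Theorem~\ref{thm:disc} also holds for metrics with polynomial coefficients, if the condition near $\partial\DD$ is dropped. Thus no $C^k$ norm of $g-\euc$ bounds the least bending energy of a plate, even for analytic metrics close to the flat one.

\paragraph{The sign of the curvature}
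Our metrics have curvature of both signs in every neighborhood of $\cZ$. Some negative curvature is necessary, by \cite{Lin85}. Positive curvature is used in the proof to enclose the island, and we do not know whether there are examples with $K\le0$.

\paragraph{Rates and lower integrability}
The proof relies on compactness and gives no rate of divergence in Corollary~\ref{cor:energy}. It also says nothing about immersions in $W^{2,p}$ with $p<2$. Square integrability of the second derivatives is used both for the Darboux equation and for the integrations by parts in Step~V.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{Proof of Lemma~\ref{lem:line}}\label{sec:appA}

After rescaling $x$, $y$ and $v$ by the same factor, we may assume that $\gamma=1$. Write $G=\cos(xy)$.

\paragraph{The partial Legendre transform}
Set
\[
p=v_x,\qquad s=v_y/G,\qquad N=\sqrt{1-p^2-s^2},\qquad T=\frac{s}{(1-p^2)N}.
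\]
Then $\partial T/\partial s=N^{-3}$, and $s$ and $N$ are smooth functions of $(p,T)$. In the orthonormal frame $(\partial_x,\partial_y/G)$, the Darboux equation reads
\[
(dp-sG_x\,dy)\wedge(ds+pG_x\,dy)=-G_{xx}N^2\,dx\wedge dy .
\]
Dividing by $N^3$, we obtain $dp\wedge dT+d(G_x/N)\wedge dy=0$. Also $dp\wedge dx+d(Gs)\wedge dy=0$, since $dv$ is closed.

Let $P$ be a compact interval in the interior of the range of $v_x(\cdot,0)$. For $p\in P$ and small $y\ne0$ we may use $(p,y)$ as coordinates, because $v_{xx}>0$. With $Z=xy$, the two identities become
\begin{equation}\label{eq:system}
\partial_y(Z/y)+\partial_p\Phi_2=0,\qquad\partial_yT-y\,\partial_p\Phi_1=0,\qquad\Phi=\Big(\frac{\sin Z}{N},\ s\cos Z\Big).
\end{equation}

We claim that $Z$ and $T$ extend continuously to $y=0$. For $Z$ this holds because $x$ is bounded. As $(p',y)\to(p,0)$, all limit points of $x(p',y)$ lie in the interval $I_p=\{v_x(\cdot,0)=p\}$. So for $T$ it suffices to show that $v_y(\cdot,0)$ is constant on $I_p$. The Christoffel symbols are $O(|y|)$, so $D^2v\ge-C|y|$. For $x_1,x_2\in I_p$, Taylor's formula on the segment from $(x_1,0)$ to $(x_2,y)$ gives
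\[
v(x_2,y)-v(x_2,0)\ge v_y(x_1,0)\,y-C|y|\big(|x_2-x_1|^2+y^2\big).
\]
Letting $y\to0$ from both sides gives $|v_y(x_2,0)-v_y(x_1,0)|\le C|x_2-x_1|^2$, and the claim follows.

The interval $I_p$ is a single point for all but countably many $p$. Hence neither $x=Z/y$ nor $T$ has a jump across $y=0$ for almost every $p$, and \eqref{eq:system} holds across this line in the sense of distributions.

\paragraph{A linear estimate}
Fix $p_0$ in the interior of $P$, let $T_0=T(p_0,0)$, and set $V=(Z,T-T_0,p-p_0)$. Then
\[
\Phi=\text{const}+(\alpha_1V_1+c_1V_3,\ \alpha_2V_2+c_2V_3)+\Psi(V),
\]
where $\alpha_1=1/N(p_0,T_0)$ and $\alpha_2=N(p_0,T_0)^3$ are positive, and $\Psi$ is smooth with $\Psi(V)=O(|V|^2)$. Let $\chi(p,y)$ be a product cutoff function, equal to $1$ near $(p_0,0)$ and supported where $|V|<\e$. Put $W=\chi V$ and $F=\chi\Psi(V)$. Then
\[
\partial_y(W_1/y)+\partial_p(\alpha_2W_2+F_2)=R_1,\qquad
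\partial_yW_2-y\,\partial_p(\alpha_1W_1+F_1)=yR_2 .
\]
Because $\chi_y$ vanishes near $y=0$, each $R_i$ is a linear combination of $1$ and the components of $V$ and $\Psi(V)$, with smooth coefficients supported in $\supp\chi$. Take the Fourier transform in $p$, and integrate $\partial_y\big(\widehat W_1\overline{\widehat W_2}/y\big)$ over $y$. The result is
\[
i\xi\int\big(\alpha_1|\widehat W_1|^2+\alpha_2|\widehat W_2|^2+\widehat W_1\overline{\widehat F_1}+\widehat F_2\overline{\widehat W_2}\big)\,dy=\int\big(\widehat R_1\overline{\widehat W_2}+\widehat W_1\overline{\widehat R_2}\big)\,dy .
\]
The component $W_3$ is smooth, and we include $\partial_pW_3$ as a third component of $R$. Then
\begin{equation}\label{eq:linear}
\|\widehat W(\xi,\cdot)\|_{L^2}\le C_0\big(\|\widehat F(\xi,\cdot)\|_{L^2}+|\xi|^{-1}\|\widehat R(\xi,\cdot)\|_{L^2}\big),
\end{equation}
where $C_0$ depends only on $\alpha_1$ and $\alpha_2$.

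\paragraph{Regularity in $p$}
Let $\|\cdot\|$ be the norm of $L^2(\R^2)$, and let $\delta_\tau$ be the difference operator in $p$ with step $\tau$. We have $|\delta_\tau F|\le C\e|\delta_\tau W|+C_\chi|\tau|$. For small $\e$, \eqref{eq:linear} gives $\|\delta_\tau W\|\le C_\chi|\tau|$, so $\partial_pW\in L^2$.

Let $P_j$, $j\ge0$, be the Littlewood--Paley projections in $p$. Say that $U\in B^m$ if $\|P_jU\|\le C2^{-jm}$. We have shown that $V\in B^1$ near $(p_0,0)$. Suppose that $V\in B^m$ near this point for some $m\ge1$. Choose $\chi$ as above and a second cutoff function $\tilde\chi$, equal to $1$ on $\supp\chi$, such that $U=\tilde\chi V$ lies in $B^m$ and $|U|\le\e$. We use Meyer's formula \cite{Mey81},
\[
\Psi(U)=\sum_{i\ge0}M_i\,P_iU,\qquad M_i=\int_0^1D\Psi\Big(\sum_{j<i}P_jU+\theta P_iU\Big)\,d\theta,\qquad\|\partial_p^lM_i\|_{L^\infty}\le C_l\,\e\,2^{il}.
\]
It implies that $\Psi(U)\in B^m$, and hence that $R\in B^m$. Next, $\chi P_iU=P_iW+[\chi,P_i]U$, and the standard commutator estimate gives $\|\partial_p^l[\chi,P_i]U\|\le C2^{i(l-m-1)}$. We insert this into $F=\sum_iM_i\,\chi P_iU$, and use $\|P_j\psi\|\le C2^{-jl}\|\partial_p^l\psi\|$ with $l=m+2$ for $i<j$. By \eqref{eq:linear}, the numbers $a_j=\|P_jW\|$ satisfy
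\[
a_j\le C_m\,\e\sum_i\min\big(1,2^{(m+2)(i-j)}\big)\,a_i+C\,2^{-j(m+1)},
\]
where $C_m$ does not depend on the cutoff functions. For $L\ge1$ let $A_L=\sup_j2^{jm}\min(2^j,L)\,a_j$, which is finite. The last inequality gives $A_L\le4C_m\e A_L+C$. Taking $\e\le1/(8C_m)$ and letting $L\to\infty$, we get $W\in B^{m+1}$.

Since $p_0$ was arbitrary and the solution is smooth for $y\ne0$, all $p$-derivatives of $Z$, $T$ and $\Phi$ are locally in $L^2$. By \eqref{eq:system}, the same holds for $x_y$ and $T_y$. Integrating in $y$ from a level $y\ne0$, we find that all $p$-derivatives of $x$ and $T$ are continuous. Repeated use of \eqref{eq:system} shows that $x$ and $T$ are smooth functions of $(p,y)$.

\paragraph{Conclusion}
If $v(\cdot,0)$ is not affine, we can choose $P$ with nonempty interior. By continuity $v_x(x(p,0),0)=p$, so the smooth nondecreasing function $x(\cdot,0)$ is not constant. At a point where $x_p>0$, the map $(p,y)\mapsto(x,y)$ is a local diffeomorphism. Near the image of that point, $Dv=(p,Gs)$ is smooth and $v_{xx}=1/x_p>0$. This proves (i).

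In the situation of (ii), the transforms $(x_n,T_n)$ of $v_n$ converge to $(x,T)$ uniformly, and in $C^\infty_\loc$ for $y\ne0$. Each of them is smooth by the argument above. We repeat that argument with the values $p_0,T_0$ of the limit. For each $m$, the neighborhood of $(p_0,0)$ and the resulting bounds can then be chosen independently of $n$, for $n$ large. Hence $(x_n,T_n)\to(x,T)$ in $C^\infty_\loc$. Since $x_p>0$, inverting the transform proves (ii). \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Lemma~\ref{lem:Dirichlet}}\label{sec:appB}

We use elliptic regularization and the continuity method. For $\theta\in[0,1]$, let $(g',K',\varphi')$ be the convex combination of $(g,K_g,v)$ and $(g_n,K_{g_n},\varphi_n)$ with weights $1-\theta$ and $\theta$. For $\e\in[0,1]$ let $\nu'=\nu+\e$. With all derivatives taken in the metric $g'$, define
\[
F(w)=\det\nolimits_{g'}(\nabla^2w+\nu'g')-K'(1-|\nabla w|^2)-\nu'\Delta\varphi'-\nu'^2 .
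\]
For $\theta=1$ and $\e=0$, the equation $F(w)=0$ is that of the lemma. For $\theta=0$ it is solved by $v$. Moreover, $F(\varphi')\to0$ uniformly as $n\to\infty$. All constants below are independent of $\theta$, $\e$ and large $n$.

Fix a small $\delta_0>0$ and let $\mathcal U=\{w\in C^\infty(B):\|w-v\|_{C^4}\le\delta_0\}$. On $\mathcal U$, the quantities $\nabla^2w(\partial_x,\partial_x)$ and $1-|\nabla w|^2$ are bounded below by a positive constant, and so is $\Delta\varphi'$. The linearization of $F$ at $w\in\mathcal U$ has the form $a^{ij}\partial_{ij}+b^i\partial_i$, with $a^{yy}\ge c$. If $F(w)\ge0$, then $\nabla^2w+\nu'g'\ge0$ and
\[
(a^{ij})\ge c\,(K_g+\nu+\e)\,\mathrm{Id}.
\]
Let $\Sigma$ be the zero set of $K_g+\nu$. The linearization at a solution is then uniformly elliptic outside every neighborhood of $\Sigma$.

\paragraph{Comparison}
Let $w\in W^{2,2}\cap C^1(B)$ satisfy $F(w)=0$ and $\nabla^2w+\nu'g'\ge0$ almost everywhere. Let $w'\in\mathcal U$ have the same boundary values, with $\|F(w')\|_{L^\infty}$ small. We claim that
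\begin{equation}\label{eq:comparison}
\|w-w'\|_{L^\infty}\le C\,\|F(w')\|_{L^\infty}.
\end{equation}
Since $a^{yy}\ge c$, for a large fixed $\lambda$ and every small $s>C\|F(w')\|_{L^\infty}$ the functions $w^\pm=w'\pm se^{\lambda y}$ satisfy $\pm F(w^\pm)>0$. In particular, $\nabla^2w^++\nu'g'>0$.

Suppose that $w-w^+$ has an interior minimum at $z_0$. By the Bony--Lions maximum principle \cite{Lio83}, there are points $z_j\to z_0$, outside any given null set, at which $D^2(w-w^+)\ge-o(1)$. Also $Dw(z_j)\to Dw^+(z_0)$. The determinant is monotone on nonnegative matrices, so
\[
0=F(w)(z_j)\ge F(w^+)(z_0)-o(1),
\]
a contradiction. In the same way, $w-w^-$ has no interior maximum. Thus $|w-w'|\le Cs$, which proves \eqref{eq:comparison}.

\paragraph{A priori estimates}
We show that solutions $w\in\mathcal U$ of $F(w)=0$, $w|_{\partial B}=\varphi'$, are bounded in $H^m(B)$ for every $m\ge5$. Outside any neighborhood of $\Sigma$, all derivatives of $w$ are bounded by the interior and boundary Schauder estimates.

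For an ordered list of indices $I=(l_1,\dots,l_m)$, let $w_I$ be the corresponding derivative, and let $I_r$ be the list with $l_r$ omitted. Differentiating the equation gives
\begin{equation}\label{eq:differentiated}
a^{ij}\partial_{ij}w_I+b^i\partial_iw_I+\sum_{r=1}^m(\partial_{l_r}a^{ij})\,\partial_{ij}w_{I_r}=R_I .
\end{equation}
The remainder $R_I$ is a sum of products of derivatives of $w$ with bounded coefficients. In each product, the orders in excess of four add up to at most $m-4$. By the $C^4$ bound and the Gagliardo--Nirenberg inequalities, $\|R_I\|_{L^2}\le C(1+\|w\|_{H^m})$.

Let $0\le\chi\le1$ be a cutoff function supported in the interior of $B$ and equal to $1$ near $\Sigma$. Multiply \eqref{eq:differentiated} by $\chi w_I$, sum over $I$ and integrate by parts. Terms containing derivatives of $\chi$ are bounded. With $W=w_{I_r}$, summing over $l=l_r$ and integrating by parts twice gives
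\[
\int\chi\,(\partial_la^{ij})\,W_{ij}W_l=\frac12\int\chi\,(\partial_{ll}a^{ij})\,W_iW_j+O\big(1+\|w\|_{H^m}^2\big).
\]
The coefficients $a^{ij}$ and $b^i$ are bounded in $C^2$. It follows that
\begin{equation}\label{eq:energyestimate}
\sum_I\int\chi\,a(Dw_I,Dw_I)\le C\big(1+\|w\|_{H^m}^2\big).
\end{equation}

Let $\xi=a^{yj}\partial_j$, so that $|\xi\psi|^2\le a^{yy}\,a(D\psi,D\psi)$. For $\delta>0$ let $\eta(y)=\max(-\delta,\min(y,\delta))$. Then, by \eqref{eq:energyestimate},
\[
\int_{\{|y|<\delta\}}\chi\,a^{yy}w_I^2=-\int\eta\,\Div(\chi w_I^2\,\xi)\le C\delta\big(1+\|w\|_{H^m}^2\big),
\]
with $C$ independent of $\delta$. The set $\{\chi=1\}\cap\{|y|<\delta\}$ is a neighborhood of $\Sigma$. Hence
\[
\|w\|_{H^m}^2\le C_\delta+C\delta\,\|w\|_{H^m}^2,
\]
and the required bound follows by taking $\delta$ small.

\paragraph{Existence and uniqueness}
By \eqref{eq:comparison} with $w'=\varphi'$, the solutions in $\mathcal U$ converge uniformly to $v$ as $n\to\infty$. By the a priori estimates and interpolation, they converge in $C^\infty(B)$, uniformly in $\theta$ and $\e$. In particular, for large $n$ every solution in $\mathcal U$ satisfies $\|w-v\|_{C^4}\le\delta_0/2$.

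Fix such an $n$ and $\e>0$. The set of $\theta$ for which there is a solution in $\mathcal U$ contains $0$. It is closed by the a priori estimates. It is open by the implicit function theorem, since the linearization is uniformly elliptic and has no zeroth-order term. So it contains $1$. Letting $\e\to0$ along a subsequence gives the solution $w_n$, and $w_n\to v$ in $C^\infty(B)$. Uniqueness follows from \eqref{eq:comparison} with $w'=w_n$.

Finally, solve $(L_n+\e\Delta)\psi=\phi_n$ with $\psi|_{\partial B}=0$. The barrier $e^{\lambda y}$ gives $\|\psi\|_{L^\infty}\le C\|\phi_n\|_{L^\infty}$, and Schauder estimates bound all derivatives of $\psi$ away from $\Sigma$. The coefficients are bounded in $C^\infty(B)$, so $\psi$ satisfies \eqref{eq:differentiated} with $\|R_I\|_{L^2}\le C(1+\|\psi\|_{H^m})$. The argument above then bounds $\psi$ in every $H^m(B)$, uniformly in $n$ and $\e$. Letting $\e\to0$ completes the proof. \qed

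%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
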